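\documentclass[11pt,a4paper]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\s}{\sigma}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}
\title{\bf Critical fluctuation fields and the dynamical exponent\\ of the planar Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Motivated by the higher order fluctuation fields of \cite{ACR}, we ask on which time scale the fluctuation fields of a lattice gas evolve at a critical point. For the planar Ising model in equilibrium we prove that the dynamical exponent of the Glauber dynamics is at most $23/8$. Up to logarithms, the critical measure satisfies a Poincar\'e inequality with constant $n^{23/8}$ on boxes of side $n$, the critical autocorrelation is at most $t^{-2/23}$, and the relaxation time of the magnetization is at most $(\beta_c-\beta)^{-23/8}$. It follows that particle conservation changes the dynamical exponent at this critical point. The proof uses an irreversible process which preserves the Ising measure and carries fluctuations away at positive speed.
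\end{abstract}

\tableofcontents

\section{Introduction}

For a reversible lattice gas with product invariant measures, one studies the density fluctuation field
\[
n^{-d/2}\sum_{x\in\Z^d}\varphi(x/n)\,\big(\eta_x(n^2t)-\rho\big),
\]
whose limit is an Ornstein--Uhlenbeck process. Following the work of Gon\c calves and Jara \cite{GJ} on the quadratic field, Ayala, Carinci and Redig \cite{ACR} described the fields of all orders for systems with orthogonal self-duality. Gu and Zhou \cite{GZ} treated the quadratic field for non-gradient exclusion processes. In all these works the normalization $n^{-d/2}$ and the time scale $n^2$ are known in advance.

At a critical point both change. For the planar Ising model the right normalization is $n^{-15/8}$, and at a fixed time the field converges to the continuum magnetization field \cite{CGN}. The time scale $n^z$ is not known, and any dynamical limit theorem has to begin with it.

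The physical theory \cite{HH} predicts two universality classes. Without a conservation law (Glauber dynamics, Model A) there is no conjectured formula for $z$, and simulations give $z\approx2.17$ \cite{NB}. With particle conservation (Kawasaki dynamics, Model B) the prediction is $z=15/4$. For Model A, the classical bound $z\ge7/4$ \cite{Ha} was improved to $z\ge2$ in \cite{MSW}. In the other direction, Lubetzky and Sly \cite{LS} proved that $z$ is finite. Their exponent is expressed through crossing probabilities, and we know of no published upper bound comparable to the expected value. For the related problem at low temperature see \cite{GG}.

In this paper we prove that in equilibrium the exponent of Model A satisfies
\[
z\le\frac{23}{8}=2.875 .
\]
We do so for three definitions of $z$: through the Poincar\'e inequality, through the decay of the critical autocorrelation, and through the divergence of the relaxation time as $\beta\uparrow\beta_c$. Since $23/8<15/4$, the bound separates the two universality classes. There is a range of time scales on which the Glauber dynamics completely renews the critical fields of all orders, while the Kawasaki dynamics does not move them. We also show that the exponent of Model B lies between $15/4$ and $39/8$.

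The tool that takes the place of duality is an irreversible process, found by K\"unsch \cite{Ku} and studied by Godr\`eche and Bray \cite{GB}. In it each spin sees only its northern and eastern neighbours, and yet the Ising measure is invariant. It is a familiar principle that a fast irreversible chain gives an isoperimetric inequality \cite{CLP}. What is new here is to apply this principle to K\"unsch's process in a diagonal strip, and to combine it with monotonicity so that the inequality is used in $L^1$, without the usual loss of a square.

We do not determine either exponent. Our results concern the infinite-volume equilibrium state. They do not cover arbitrary initial configurations, or boxes with a fixed boundary condition as in \cite{LS}.

The paper is organized as follows. Section 2 introduces the models and Section 3 the fields. Section 4 studies the directed process. Section 5 states the results and outlines the proofs, which occupy Sections 6 and 7. Some equilibrium estimates are proved in the Appendix.

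\section{The models}

\subsection{The Ising lattice gas}

Configurations are elements $\s$ of $\{-1,1\}^{\Z^2}$, and $\s_x=1$ means that there is a particle at $x$. We fix $0<\beta\le\beta_c=\frac12\log(1+\sqrt2)$ and write $\delta=\beta_c-\beta$. For finite $\Lambda\subset\Z^2$ and $g:\Lambda\to\R$, let $\langle\cdot\rangle_{\Lambda,g}$ be the expectation for the probability measure proportional to
\[
\exp\Big(\beta\sum_{\{x,y\}\subset\Lambda,\ x\sim y}\s_x\s_y+\sum_{x\in\Lambda}g_x\s_x\Big).
\]
A boundary condition is a particular choice of $g$. We write $\mu^+_\Lambda$ for the measure with plus boundary condition, and $\mu$ for the unique Gibbs measure on $\Z^2$ at zero field. The norm $\|\cdot\|_2$ is that of $L^2(\mu)$. We put
\[
\Lambda_r=[-r,r]^2\cap\Z^2,\qquad m(r)=\mu^+_{\Lambda_r}(\s_0),
\]
and $|x|$ is the maximum norm of $x$.

Positive constants $c,C$ may change from line to line. They do not depend on $\beta$ or on any scale parameter. The conditional law of one spin given all the others gives probability at least $c$ to each value. We call this the finite energy property.

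\subsection{Two reversible dynamics}

Let $\s^x$ be $\s$ with the spin at $x$ reversed, and $\nabla_xF(\s)=F(\s^x)-F(\s)$. Let $E_x$ be the conditional expectation given all spins except $\s_x$.

\begin{description}
\item[Glauber dynamics.] For $\Lambda\subset\Z^2$ the generator is
\[
\cL^\Lambda F=\sum_{x\in\Lambda}(E_xF-F),
\]
and the semigroup is $P^\Lambda_t$. Spins outside $\Lambda$ do not move. We write $P_t=P_t^{\Z^2}$ and $\cE(F)=\sum_x\|F-E_xF\|_2^2$. By finite energy, $\cE(F)$ is comparable to $\sum_x\|\nabla_xF\|_2^2$.

\item[Kawasaki dynamics.] For a nearest-neighbour bond $b$, let $\s^b$ be $\s$ with the spins at the two ends of $b$ exchanged, and $\nabla_bF(\s)=F(\s^b)-F(\s)$. The exchange occurs at rate $(1+e^{\beta\nabla_bH})^{-1}$, where formally $H=-\sum_{\{x,y\}:\,x\sim y}\s_x\s_y$. The semigroup is $P^K_t$. Its Dirichlet form $\cE^K(F)$ is comparable to $\sum_b\|\nabla_bF\|_2^2$. For $\beta=0$ this would be the symmetric exclusion process.
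\end{description}

Both are reversible for $\mu$. The Glauber dynamics is attractive \cite{Li}: $P_t^\Lambda$ preserves increasing functions, and freezing some spins at $+1$ produces a stochastically larger process.

\subsection{Equilibrium estimates}

We use freely the FKG and Griffiths inequalities and monotonicity in the boundary condition. Stochastic order is denoted by $\preceq$. If $\pi\preceq\pi'$, a monotone coupling shows that, for $G$ depending only on the spins in a set $B$,
\begin{equation}\label{tv}
|\pi'(G)-\pi(G)|\le\|G\|_\infty\sum_{x\in B}\big(\pi'(\s_x)-\pi(\s_x)\big).
\end{equation}
We also need three published results.

\begin{enumerate}
\item \underline{Decay of correlations}. We have
\begin{equation}\label{decay}
\mu(\s_0\s_x)\le C(1+|x|)^{-1/4},\qquad m(r)\le C(1+r)^{-1/8},\qquad \mu(\s_0\s_x)\le e^{-4\delta|x|}.
\end{equation}
For the first two bounds at $\beta_c$ see \cite{MW,DHN}. Griffiths' inequality extends them to $\beta<\beta_c$. For the third, the rate of decay along an axis is $-\log\tanh\beta-2\beta\ge4\delta$ \cite{MW}. Supermultiplicativity turns this rate into a bound, and \cite{MM} extends the bound to all $x$.

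\item \underline{Crossing estimate} \cite{DHN}. Consider the random cluster representation of the model at $\beta\le\beta_c$. For every $r\ge1$ and every boundary condition, with probability at least $c$ no open path crosses the annulus $\Lambda_{2r}\setminus\Lambda_r$.

\item \underline{The Ding--Song--Sun inequality} \cite[Corollary 1.3]{DSS}. For all $\Lambda$ and $g$,
\begin{equation}\label{dss}
0\le\langle\s_x\s_y\rangle_{\Lambda,g}-\langle\s_x\rangle_{\Lambda,g}\langle\s_y\rangle_{\Lambda,g}\le\langle\s_x\s_y\rangle_{\Lambda,0}.
\end{equation}
\end{enumerate}

Integrating \eqref{dss} along a segment of fields gives
\begin{equation}\label{field}
|\langle\s_x\rangle_{\Lambda,g}-\langle\s_x\rangle_{\Lambda,g'}|\le\sum_y|g_y-g'_y|\,\langle\s_x\s_y\rangle_{\Lambda,0}.
\end{equation}
Integrating twice gives, for $Z=\sum_xa_x\s_x$ and $\theta\in\R$,
\begin{equation}\label{gauss}
\log\big\langle e^{\theta(Z-\langle Z\rangle_{\Lambda,g})}\big\rangle_{\Lambda,g}\le\frac{\theta^2}2\sum_{x,y}|a_xa_y|\,\mu(\s_x\s_y).
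\end{equation}

\section{Fluctuation fields}

In this section $\beta=\beta_c$, and $\s(t)$ is one of the two dynamics on $\Z^2$, started from $\mu$. For $\varphi\in C_c^\infty(\R^2)$ the critical fluctuation field is
\[
Y^{(n)}(\varphi,\s)=n^{-15/8}\sum_x\varphi(x/n)\,\s_x,\qquad Y^{(n)}_t(\varphi)=Y^{(n)}(\varphi,\s(t)).
\]
Time is not rescaled, because its scale is what we want to find. The field of order $k$, tested against $\varphi^{\otimes k}$, is
\[
Y^{(n,k)}_t(\varphi)=n^{-15k/8}\sum_{x_1,\dots,x_k}\ \prod_{i=1}^k\varphi(x_i/n)\,\s_{x_i}(t)=Y^{(n)}_t(\varphi)^k .
\]
By \cite{CGN}, $Y^{(n)}_0$ converges in law to the continuum magnetization field $Y$. By \eqref{decay} and \eqref{gauss}, every moment of $Y_0^{(n)}(\varphi)$ is bounded uniformly in $n$.

\begin{definition}
Let $(t_n)$ be a sequence of times.
\begin{itemize}
\item The fields are \emph{frozen} at times $t_n$ if $Y^{(n,k)}_{t_n}(\varphi)-Y^{(n,k)}_0(\varphi)\to0$ in $L^2$ for all $k$ and $\varphi$.
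\item The fields are \emph{renewed} at times $t_n$ if $(Y^{(n)}_0,Y^{(n)}_{t_n})$ converges in finite-dimensional distributions to two independent copies of $Y$, and
\[
\Cov\big(Y^{(n,k)}_0(\psi),\,Y^{(n,l)}_{t_n}(\varphi)\big)\to0\qquad\text{for all }k,l,\varphi,\psi .
\]
\end{itemize}
\end{definition}

\section{The directed process}

\subsection{Diagonal strips}

We return to general $\beta\le\beta_c$. For $x=(x_1,x_2)$ define the height $h(x)=x_1+x_2$ and the transversal coordinate $w(x)=x_1-x_2$. A \emph{strip of width} $N\ge2$ is a set
\[
S=\{x\in\Z^2:\ i<w(x)<i+N\},\qquad i\in\Z .
\]
When we work in $S$, all spins outside $S$ equal $+1$. The \emph{windows} of $S$ are the sets $W_r=\{x\in S:|h(x)|\le r\}$. The strip has a unique Gibbs measure $\mu_S=\lim_r\mu^+_{W_r}$, which is reversible for $P^S_t$.

Given integers $\kappa\ge1$ and $L\ge\kappa N$, we put
\[
\nu^\pm=\mu_S(\,\cdot\mid\s\equiv\pm1\text{ on }W_L),\qquad M=\sum_{x\in W_{2L}}\s_x,\qquad\lambda=C_0\,\kappa^{1/2}L^{15/8},
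\]
where $C_0\ge3$ is a large constant. Note that $|W_{2L}|\le N(2L+1)\le3L^2$. The next lemma is proved in the Appendix.

\begin{lemma}\label{static}
The following estimates hold.
\begin{itemize}
\item[(a)] For $r\ge L$, we have $\sum_{x\in S\setminus W_r}\big(\nu^+(\s_x)-\nu^-(\s_x)\big)\le CN^3e^{-c(r-L)/N}$.
\item[(b)] If $0\in S$, then $\mu^+_{W_L}(\s_0)-\mu_S(\s_0)\le CNe^{-c\kappa}$.
\item[(c)] We have $\mu_S(|M|>\lambda)\le e^{-\kappa}$. The same holds for the Gibbs measure in which one further line $\{w=j\}\subset S$ is fixed to $+1$.
\item[(d)] If $\Lambda_{2n}\subset S$, the marginals of $\mu$ and $\mu_S$ on $\Lambda_n$ have a ratio between $c$ and $C$.
\end{itemize}
\end{lemma}

\subsection{The generator and its adjoint}

Let $e_1,e_2$ be the unit vectors, and set
\[
c_x(\s)=e^{-2\beta\s_x(\s_{x+e_1}+\s_{x+e_2})},\qquad c^*_x(\s)=e^{-2\beta\s_x(\s_{x-e_1}+\s_{x-e_2})},
\]
\[
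\cA G=\sum_{x\in S}c_x\nabla_xG,\qquad\cA^*G=\sum_{x\in S}c^*_x\nabla_xG .
\]
The rates $c_x$ are those of \cite{Ku,GB}. Let $U_t$ be the Markov semigroup generated by $\cA$. Write $\Delta_x(G)=\|\nabla_xG\|_\infty$, and let $\cD$ be the space of continuous functions on $\{-1,1\}^S$ with $\sum_x\Delta_x(G)<\infty$. Both $U_t$ and $P^S_t$ preserve $\cD$ \cite[Theorem I.3.9]{Li}.

The point of the next lemma is that diagonal walls do not destroy the invariance of the Gibbs measure.

\begin{lemma}\label{adjoint}
For $F,G\in\cD$ we have $\mu_S(F\,\cA G)=\mu_S(G\,\cA^*F)$. In particular $\mu_S(U_tG)=\mu_S(G)$, and
\begin{equation}\label{transport}
\big|\mu_S\big(F\,(G-U_tG)\big)\big|\le Ct\,\|G\|_\infty\sum_{x\in S}\mu_S\big(|\nabla_xF|\big).
\end{equation}
\end{lemma}

\begin{proof}
Reversing $\s_x$ multiplies the Gibbs weight by $c_xc_x^*$, and $c_x(\s^x)=1/c_x(\s)$. Hence
\[
\mu_S\big(F(\s)\,c_x(\s)\,G(\s^x)\big)=\mu_S\big(F(\s^x)\,c_x^*(\s)\,G(\s)\big).
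\]
For local $F,G$ and all large $r$, this gives
\begin{equation}\label{ibp}
\mu_S(G\,\cA^*F)-\mu_S(F\,\cA G)=\mu_S(FG\,B_r),\qquad B_r=\sum_{x\in W_r}(c_x-c_x^*).
\end{equation}
Taking $F=G=1$ shows that $\mu_S(B_r)=0$. With $a=\cosh2\beta$ and $b=\sinh2\beta$,
\[
c_x-c_x^*=-ab\,\s_x\big(\s_{x+e_1}+\s_{x+e_2}-\s_{x-e_1}-\s_{x-e_2}\big)+b^2\big(\s_{x+e_1}\s_{x+e_2}-\s_{x-e_1}\s_{x-e_2}\big).
\]
Three cancellations occur in the sum $B_r$.
\begin{itemize}
\item The terms with $b^2$ telescope along each line $\{w=j\}$.
\item A bond with both ends in $W_r$ appears twice, with opposite signs.
\item A site $x$ next to a wall has two neighbours in that wall, either $x+e_1$ and $x-e_2$, or $x+e_2$ and $x-e_1$. Both carry the spin $+1$, and they appear with opposite signs.
\end{itemize}
Thus $|B_r|\le CN$, and $B_r$ depends only on spins with $|h|\ge r-1$.

Suppose $FG$ depends only on $W_L$. The measure $\mu_S$ and all its conditional measures given the spins in $W_L$ lie between $\nu^-$ and $\nu^+$. By \eqref{tv} and Lemma \ref{static}(a), the right side of \eqref{ibp} tends to zero as $r\to\infty$. This proves the identity for local functions.

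For $F,G\in\cD$, approximate by setting the spins outside a large window to $+1$. This does not increase any $\Delta_x$, so dominated convergence applies. Finally,
\[
\mu_S\big(F\,(U_tG-G)\big)=\int_0^t\mu_S\big(U_sG\cdot\cA^*F\big)\,ds ,
\]
which gives invariance (take $F=1$) and \eqref{transport}.
\end{proof}

\subsection{Transport at positive speed}

\begin{lemma}\label{speed}
Let $G$ depend only on the spins in $W_{2L}$, with $|G|\le1$. There is a function $\widetilde G$ of the spins with $h>2L$ such that $|\widetilde G|\le1$ and
\[
\|U_{13L}G-\widetilde G\|_\infty\le6L^2e^{-L}.
\]
\end{lemma}

\begin{proof}
We have $c_x(\s)+c_x(\s^x)\ge2$. For $y\neq x$, the quantity $\Delta_y(c_x)$ vanishes unless $y\in\{x+e_1,x+e_2\}$, and then it is at most $e^{4\beta_c}<6$. By \cite[Theorem I.3.9]{Li}, coordinatewise,
\[
\Delta(U_tG)\le e^{-2t}e^{t\Gamma}\Delta(G),\qquad(\Gamma v)_y=6\,(v_{y-e_1}+v_{y-e_2}).
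\]
For the weighted norm $\sum_ye^{-3h(y)}|v_y|$, the operator $\Gamma$ has norm at most $12e^{-3}<1$. Therefore
\[
\sum_{y:\,h(y)\le2L}\Delta_y(U_tG)\le e^{6L}e^{-t}\sum_ye^{-3h(y)}\Delta_y(G)\le6L^2e^{12L-t}.
\]
Take $t=13L$, and let $\widetilde G$ be $U_tG$ evaluated with all spins at heights $h\le2L$ set to $+1$.
\end{proof}

\section{Main result}

\subsection{Heuristics: the exponent $1+\frac{15}8$}

Take a strip of width $N$ in equilibrium, and favour plus spins in a window of length of order $N$. Under the Glauber dynamics the density $f_t$ of the perturbed law remains an increasing function. The excess magnetization therefore decreases at a rate comparable to the total influence $I=\sum_x\mu_S(|\nabla_xf_t|)$.

The same quantity $I$ bounds the rate at which the directed process changes the perturbed law. Within a time of order $N$ that process removes any perturbation from the window. So as long as the perturbation is visible, $I$ is at least of order $1/N$. The excess magnetization to be removed is of order $N^{15/8}$. This takes a time of order at most $N\cdot N^{15/8}$.

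\subsection{Main theorems}

For $\beta<\beta_c$ the relaxation time of the magnetization is
\[
\tau(\beta)=\frac1{\chi}\int_0^\infty\sum_x\mu(\s_xP_t\s_0)\,dt,\qquad\chi=\sum_x\mu(\s_0\s_x).
\]
Dynamical scaling predicts $\tau(\beta)\approx\delta^{-z}$. At $\beta_c$ it predicts $\mu(\s_0P_t\s_0)\approx t^{-1/(4z)}$ and a Poincar\'e constant $n^z$ at scale $n$.

\begin{theorem}\label{main}
There is a constant $C$ such that the following holds for all $0<\beta\le\beta_c$.
\begin{itemize}
\item[(a)] For $n\ge2$ and every function $F$ of the spins in $\Lambda_n$,
\[
\Var_\mu(F)\le C\,n^{23/8}(\log n)^{10}\,\cE(F).
\]
\item[(b)] For $t\ge2$,
\[
\mu(\s_0P_t\s_0)\le C\,t^{-2/23}(\log t)^{1/2}.
\]
\item[(c)] If $\beta<\beta_c$, then
\[
\tau(\beta)\le C\,(\beta_c-\beta)^{-23/8}\,|\log(\beta_c-\beta)|^8 .
\]
\end{itemize}
\end{theorem}

\begin{theorem}\label{fields}
Let $\beta=\beta_c$ and $\varepsilon>0$.
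\begin{itemize}
\item[(a)] Under the Glauber dynamics the fields are renewed if $t_n\ge n^{23/8+\varepsilon}$.
\item[(b)] Under the Kawasaki dynamics they are frozen if $t_n=o(n^{15/4})$, and renewed if $t_n\ge n^{39/8+\varepsilon}$.
\end{itemize}
In particular, at times $t_n=n^a$ with $23/8<a<15/4$, the fields of all orders are renewed by the first dynamics and frozen under the second.
\end{theorem}

\begin{remark}
By finite energy, Theorem \ref{main}(a) bounds the inverse spectral gap of the heat-bath dynamics for the marginal of $\mu$ on $\Lambda_n$. The freezing in Theorem \ref{fields}(b) is the classical test function bound, included for comparison.
\end{remark}

\subsection{Strategy of the proof}

\begin{enumerate}
\item Using the directed process, we close a differential inequality for the excess magnetization in a strip (Section \ref{closing}).
\item We compare the plane with a strip and obtain Theorem \ref{main}(b) and (c) (Section \ref{plane}).
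\item By induction on the width of the strip we treat arbitrary initial values in a window, and obtain Theorem \ref{main}(a) (Section \ref{induction}).
\item We imitate a spin flip by sending a particle far away, and deduce Theorem \ref{fields} (Section \ref{kawasaki}).
\end{enumerate}

\section{Proof of Theorem \ref{main}}

\subsection{Closing the inequality for the excess magnetization}\label{closing}

Let $S,N,\kappa,L,M,\lambda$ be as in Section 4. Let $f$ be a probability density with respect to $\mu_S$ which depends only on the spins in $W_L$, and which is either increasing or decreasing. Put
\[
f_t=P^S_tf,\qquad\nu_t=f_t\,\mu_S,\qquad X(t)=\sum_{x\in S}|\nu_t(\s_x)-\mu_S(\s_x)| .
\]
By reversibility, $\nu_t$ is the law at time $t$ of the Glauber dynamics in $S$ started from $f\mu_S$.

\begin{proposition}\label{key}
There is a constant $C_1$ with the following property. Put
\[
T_*=C_1\,\kappa^{3/2}L^{23/8}.
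\]
If $\nu_t(|M|>\lambda)\le q$ for all $t\ge t_0$, then
\[
X(t)\le CL^5\,(e^{-c\kappa}+q)\qquad\text{for all }t\ge t_0+T_* .
\]
\end{proposition}

\begin{proof}
We treat increasing $f$. For decreasing $f$ all signs and stochastic orders are reversed. The function $f_t$ is increasing, so $\mu_S\preceq\nu_t$ by the FKG inequality.

\emph{The derivative of $X$.} Let $p_x$ be the conditional probability that $\s_x=1$ given the other spins. Since $\cL^S\s_x=E_x\s_x-\s_x$ and $f_t$ is increasing,
\begin{equation}\label{derivative}
\frac d{dt}\nu_t(\s_x)=-\mu_S\big(f_t\,(\s_x-E_x\s_x)\big)=-2\mu_S\big(p_x(1-p_x)\,|\nabla_xf_t|\big).
\end{equation}
So every term of $X$ is non-increasing. Both $\nu_0$ and $\mu_S$ lie between $\nu^-$ and $\nu^+$. Hence Lemma \ref{static}(a) gives, for all $t$,
\begin{equation}\label{confine}
X(t)\le CL^3,\qquad\sum_{x\in S\setminus W_{2L}}|\nu_t(\s_x)-\mu_S(\s_x)|\le CL^3e^{-c\kappa}.
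\end{equation}
Summing \eqref{derivative} by monotone convergence, we see that $X$ is absolutely continuous, and that for almost every $t$
\begin{equation}\label{influence}
\sum_x\mu_S(|\nabla_xf_t|)\le-CX'(t).
\end{equation}

\emph{Bounded observables.} Let $G$ depend only on $W_{2L}$, with $|G|\le1$. By invariance of $\mu_S$,
\[
\nu_t(G)-\mu_S(G)=\mu_S\big(f_t\,(G-U_{13L}G)\big)+\big[\nu_t(U_{13L}G)-\mu_S(U_{13L}G)\big].
\]
The first term is bounded by \eqref{transport} and \eqref{influence}. In the second we replace $U_{13L}G$ by the function $\widetilde G$ of Lemma \ref{speed}, and then use \eqref{tv} and \eqref{confine}. As $L\ge\kappa$, we obtain
\begin{equation}\label{bounded}
|\nu_t(G)-\mu_S(G)|\le-CL\,X'(t)+CL^3e^{-c\kappa}.
\end{equation}

\emph{The magnetization.} Choose $G=\max(-1,\min(1,M/\lambda))$. Then $|M-\lambda G|\le3L^2\,\mathbf 1_{\{|M|>\lambda\}}$. All the differences $\nu_t(\s_x)-\mu_S(\s_x)$ have the same sign. So for $t\ge t_0$, by \eqref{confine} and Lemma \ref{static}(c),
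\begin{align*}
X(t)&\le|\nu_t(M)-\mu_S(M)|+CL^3e^{-c\kappa}\\
&\le\lambda\,|\nu_t(G)-\mu_S(G)|+3L^2(q+e^{-\kappa})+CL^3e^{-c\kappa}.
\end{align*}
Inserting \eqref{bounded} and the value of $\lambda$ gives, for almost every $t\ge t_0$,
\[
X(t)\le-C\kappa^{1/2}L^{23/8}\,X'(t)+CL^5(e^{-c\kappa}+q).
\]
The claim follows from Gronwall's lemma and $X(t_0)\le CL^3$.
\end{proof}

\subsection{From the strip to the plane}\label{plane}

\begin{proposition}\label{spin}
Let $N$ be even, $S=\{|w|<N/2\}$ and $L=\kappa N$. For every $\Lambda$ with $W_L\subset\Lambda\subset\Z^2$ and every $t\ge T_*$,
\[
\|P_t^\Lambda\s_0\|_2^2\le C\,m(\lfloor N/5\rfloor)^2+CL^5e^{-c\kappa}.
\]
\end{proposition}

\begin{proof}
Write $F=P_t^\Lambda\s_0$, $F^S=P^S_t\s_0$ and $F^W=P_t^{W_L}\s_0$.

Apply Proposition \ref{key} to $f=(1+\s_0)/(1+\mu_S(\s_0))$. Since $f_t\le2$, Lemma \ref{static}(c) allows $t_0=0$ and $q=2e^{-\kappa}$. Moreover
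\[
\Var_{\mu_S}(F^S)=\Cov_{\mu_S}(\s_0,P^S_{2t}\s_0)\le2X(2t).
\]
Also $0\le\mu_S(\s_0)\le m(\lfloor N/5\rfloor)$, because $\Lambda_{\lfloor N/5\rfloor}\subset S$. So $\mu_S((F^S)^2)$ satisfies the asserted bound.

Couple $\s\sim\mu_S$ and $\s'\sim\mu^+_{W_L}$ so that $\s\le\s'$, with $\s'=+1$ outside $W_L$. By attractiveness, $0\le F^W(\s')-F^S(\s)\le2$. By stationarity, the mean of this difference is $\mu^+_{W_L}(\s_0)-\mu_S(\s_0)$. By Lemma \ref{static}(b), its second moment is at most $CNe^{-c\kappa}$. So $\mu^+_{W_L}((F^W)^2)$ also satisfies the asserted bound.

Finally, couple $\s\sim\mu$ and $\s'\sim\mu^+_{W_L}$ so that $\s\le\s'$. Then $F(\s)\le F^W(\s')$. The function $F$ is odd under reversal of all spins, and $\mu$ is symmetric. Hence
\[
\|F\|_2^2=2\mu\big(\max(F,0)^2\big)\le2\mu^+_{W_L}\big((F^W)^2\big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(b)]
Take $\kappa=\lceil C_2\log N\rceil$ with $C_2$ large. Proposition \ref{spin} and \eqref{decay} give
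\begin{equation}\label{critical}
\|P^\Lambda_t\s_0\|_2\le CN^{-1/8}\qquad\text{if }\ t\ge CN^{23/8}(\log N)^{35/8}\ \text{ and }\ \Lambda\supset\Lambda_{CN\log N}.
\end{equation}
Now $\mu(\s_0P_t\s_0)=\|P_{t/2}\s_0\|_2^2$. For large $t$, choose the largest even $N$ that \eqref{critical} allows at time $t/2$. This gives the bound $Ct^{-2/23}(\log t)^{35/92}$. For bounded $t$ the claim is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(c)]
For $\kappa\ge1$ take $N=2\lceil\kappa/\delta\rceil$. Then $L\le C\kappa^2/\delta$ and $T_*\le C\kappa^8\delta^{-23/8}$. By \eqref{field} and \eqref{decay}, $m(r)\le C(1+r)e^{-4\delta r}$. Proposition \ref{spin}, with $\kappa$ as large as $t$ permits, yields
\[
\mu(\s_0P_t\s_0)\le C\delta^{-5}\exp\big(-c(\delta^{23/8}t)^{1/8}\big),\qquad t\ge0 .
\]
The computation \eqref{derivative} also holds in the plane. It shows that $\mu(\s_xP_t\s_0)$, which is nonnegative by the FKG inequality, is at most $\mu(\s_0\s_x)$. By the Cauchy--Schwarz inequality it is also at most $\mu(\s_0P_t\s_0)$. Using the first bound, or the geometric mean of the two, we get
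\[
\sum_x\mu(\s_xP_t\s_0)\le\min\Big(\chi,\ C\delta^{-9/2}\exp\big(-c(\delta^{23/8}t)^{1/8}\big)\Big).
\]
Integrate the first bound up to time $C\delta^{-23/8}|\log\delta|^8$ and the second afterwards, and use $\chi\ge1$.
\end{proof}

\subsection{Inductive argument and the Poincar\'e inequality}\label{induction}

The densities of $\nu^\pm$ are exponentially large, so the hypothesis of Proposition \ref{key} is no longer automatic. We obtain it from narrower strips. Let $\nu_t^\pm$ and $X^\pm$ correspond to the initial laws $\nu^\pm$.

\begin{lemma}\label{dyadic}
Fix $\kappa$ and $L$. There are constants $C_3,c_3$ such that, for every strip of width $2^j\le L/\kappa$ with $j\ge1$,
\[
X^+(t)\le\epsilon_j\ \text{ for }t\ge jT_*,\qquad X^-(t)\le\epsilon_{j+1}\ \text{ for }t\ge(j+1)T_*,
\]
where $\epsilon_j=(C_3L^5)^je^{-c_3\kappa}$.
\end{lemma}

\begin{proof}
Note that $\lambda$ and $T_*$ do not depend on the width. We prove the first bound by induction on $j$. If $j=1$, the strip is a single line and $|M|\le2L+1\le\lambda$. So Proposition \ref{key} applies with $t_0=q=0$.

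Let $j\ge2$, and freeze the middle line of $S$ at $+1$. This splits $S$ into two strips of width $2^{j-1}$. Start each of them from its own measure $\nu^+$. The two halves evolve independently, and the resulting law at time $t$ dominates $\nu_t^+$. By the inductive hypothesis, \eqref{tv} and Lemma \ref{static}(c),
\[
\nu^+_t(M>\lambda)\le e^{-\kappa}+2\epsilon_{j-1}\qquad\text{for }t\ge(j-1)T_* .
\]
Since $\mu_S\preceq\nu_t^+$, we also have $\nu_t^+(M<-\lambda)\le e^{-\kappa}$. Proposition \ref{key} now gives the first bound, provided $C_3$ is large and $c_3$ is small.

For the second bound, change the spins outside $S$ to $-1$, both in the initial law $\nu^-$ and in the dynamics. This lowers the process. The lowered process is the image, under reversal of all spins, of the process with law $\nu_t^+$. So for $t\ge jT_*$,
\[
\nu^-_t(M<-\lambda)\le\nu^+_t(M>\lambda)\le e^{-\kappa}+\epsilon_j .
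\]
Since $\nu_t^-\preceq\mu_S$, we also have $\nu_t^-(M>\lambda)\le e^{-\kappa}$. Apply Proposition \ref{key} once more.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(a)]
For bounded $n$ the claim follows from finite energy, so let $n$ be large. Choose $N=2^j\in(8n,16n]$ and $S=\{|w|<N/2\}$. Take $\kappa=\lceil C_4(\log N)^2\rceil$ and $L=\kappa N$. Then $\Lambda_{2n}\subset W_L$. If $C_4$ is large, Lemma \ref{dyadic} gives $X^\pm(T)\le1/6$ at the time
\[
T=(j+1)T_*\le Cn^{23/8}(\log n)^{39/4}.
\]

For $s\in\{-1,1\}^{W_L}$, let $\nu^s_T$ be the law at time $T$ of the dynamics started from $\mu_S(\,\cdot\mid\s=s\text{ on }W_L)$. Both $\nu_T^s$ and $\mu_S$ lie between $\nu_T^-$ and $\nu_T^+$. Comparing each of them with $\nu_T^+$ by \eqref{tv}, we find for every function $G$ of the spins in $W_L$
\[
|\nu^s_T(G)-\mu_S(G)|\le\big(2X^+(T)+X^-(T)\big)\|G\|_\infty\le\tfrac12\|G\|_\infty .
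\]
The operator $QG(s)=\nu^s_T(G)$ is the compression of $P^S_T$ to the functions of the spins in $W_L$. It is self-adjoint in $L^2(\mu_S)$. By the last display, its eigenvalues on centered functions are at most $1/2$. For a centered function $F$ of the spins in $W_L$, the spectral theorem then gives
\[
\tfrac12\mu_S(F^2)\le\mu_S\big(F\,(F-P^S_TF)\big)\le T\,\mu_S\big(F\,(-\cL^SF)\big)\le T\sum_x\mu_S\big(|\nabla_xF|^2\big).
\]

Now let $F$ depend only on $\Lambda_n$. The variance of $F$ is the infimum over constants $a$ of the mean of $(F-a)^2$. So by Lemma \ref{static}(d) we may replace $\mu_S$ by $\mu$ on both sides, at the cost of a constant factor.
\end{proof}

\section{Proof of Theorem \ref{fields}}\label{kawasaki}

In this section $\beta=\beta_c$. Constants may depend on the test functions and on $\varepsilon$, and we may assume $\varepsilon\le1$.

Let $\Phi$ be $\cos Y^{(n)}(\varphi,\cdot)$ or $\sin Y^{(n)}(\varphi,\cdot)$, minus its mean. To show that the fields are renewed, it suffices to show that the semigroup at time $t_n$ sends every such $\Phi$ to zero in $L^2(\mu)$. Indeed, the joint characteristic function of $Y_0^{(n)}(\psi)$ and $Y^{(n)}_{t_n}(\varphi)$ then factorizes in the limit. The covariances of all orders converge by the moment bounds of Section 3.

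\subsection{The Glauber dynamics}

Put $R=\lceil n^{1+\varepsilon/4}\rceil$ and $T=n^{23/8+3\varepsilon/8}$. We claim that
\begin{equation}\label{renew}
\|P^\Lambda_T\Phi\|_2\to0\qquad\text{for }\Lambda=\Lambda_R\text{ and for }\Lambda=\Z^2 .
\end{equation}
Let $Z=n^{-15/8}\sum_x|\varphi(x/n)|\,\s_x$. The functions $Z+\Phi$ and $Z-\Phi$ are increasing. We argue as in Newman's inequality \cite{Ne}. By attractiveness and the FKG inequality, $P^\Lambda_T(Z+\Phi)$ and $P^\Lambda_T(Z-\Phi)$ have nonnegative covariance. This says that $\|P^\Lambda_T\Phi\|_2\le\|P^\Lambda_TZ\|_2$.

Now apply \eqref{critical}, with $N=2\lceil n^{1+\varepsilon/8}\rceil$, around each of the $O(n^2)$ sites that appear in $Z$. For large $n$ we get
\[
\|P^\Lambda_TZ\|_2\le Cn^{1/8}N^{-1/8}\to0 .
\]
This proves \eqref{renew}, and with it Theorem \ref{fields}(a).

\subsection{Replacing a spin flip by exchanges}

In two dimensions, sending a particle to a polynomial distance costs only logarithmic factors. The next lemma is a weighted version of the moving particle argument of \cite{SY}.

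\begin{lemma}\label{move}
Let $n\ge2$, and let $g$ be a function of the spins in $x+\Lambda_{n^2}$ with $E_xg=0$. For every local $F$,
\[
|\mu(gF)|\le C(\log n)^3\,\|g\|_2\,\cE^K(F)^{1/2}+C\big(n^{-5}\|g\|_2+n^{-20}\|g\|_\infty\big)\|F\|_2 .
\]
\end{lemma}

\begin{proof}
Put $u=g\,\mathbf 1_{\{\s_x=1\}}$ and $F'(\s)=F(\s^x)$. Since $E_xg=0$, we have $\mu(gF)=\mu(u(F-F'))$. By finite energy, $\|F'\|_2\le C\|F\|_2$.

Let $\rho=n^{10}$, and let $y$ range over the sites $x+(\rho,l)$ with $0\le l<\rho$. Define
\[
a_y^\pm=\frac{\mathbf 1_{\{\s_y=\pm1\}}}{E_y\mathbf 1_{\{\s_y=\pm1\}}}.
\]
These functions are bounded, and $E_ya_y^\pm=1$. As $u$ does not depend on $\s_y$, we have $\mu(u\,a_y^-F'(\s^y))=\mu(u\,a_y^+F')$. Hence
\begin{equation}\label{split}
\mu(gF)=\mu\Big(u\,a^-_y\big(F(\s)-F((\s^x)^y)\big)\Big)+\mu\big(u(1-a_y^-)F\big)+\mu\big(u(a_y^+-1)F'\big).
\end{equation}
We average this identity over $y$. For a fixed sign, the functions $u(a_y^\pm-1)$ attached to distinct non-adjacent sites $y$ are orthogonal. So the last two terms contribute at most $C\rho^{-1/2}\|g\|_2\|F\|_2$.

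In the first term $\s_x=1$ and $\s_y=-1$. Choose an up-right path $x=x_0,\dots,x_p=y$ within distance $2$ of the segment from $x$ to $y$. Then $p\le2\rho$. Put $b_i=\{x_{i-1},x_i\}$ and $r=\lceil(\log n)^2\rceil$.

By finite energy, the probability that $r$ consecutive sites of the path carry the spin $+1$ is at most $C\rho e^{-cr}\le Cn^{-40}$. This event contributes at most $Cn^{-20}\|g\|_\infty\|F\|_2$ to \eqref{split}. Let $\Omega_y$ be the event that it does not occur and that $\s_x=1$, $\s_y=-1$.

For $\s\in\Omega_y$ let $\zeta=\s^x$, which equals $-1$ at both ends of the path. Let $j<j'$ be consecutive indices at which $\zeta$ equals $-1$, so that $j'-j\le r$. For $j\le i\le j'$, let $\xi_i$ agree with $\zeta$ outside $\{x_j,\dots,x_{j'}\}$, and equal $+1$ on this set except at $x_i$. Then
\[
\xi_{j'}=\zeta^{x_j},\qquad\xi_j=\zeta^{x_{j'}},\qquad\xi_{i-1}=\xi_i^{b_i}\quad(j<i\le j').
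\]
Put $\Theta_i\s=\xi_i$ for $j<i\le j'$. Concatenating over all pairs $(j,j')$ leads from $\s=\zeta^{x}$ to $\zeta^{y}$. Therefore
\[
|F(\s)-F((\s^x)^y)|\le\sum_{i=1}^p|\nabla_{b_i}F(\Theta_i\s)| .
\]
The configuration $\Theta_i\s$ differs from $\s$ in at most four sites. Together with $(j,j')$ it determines $\s$, and for given $i$ there are at most $r^2$ choices of $(j,j')$. Finite energy and the Cauchy--Schwarz inequality with weights $1/i$ give
\[
\mu\Big(\mathbf 1_{\Omega_y}\,|F(\s)-F((\s^x)^y)|^2\Big)\le Cr^2\log\rho\ \sum_{i=1}^pi\,\|\nabla_{b_i}F\|_2^2 .
\]
A given bond can occur as $b_i$ for only one value of $i$, and it then lies on at most a fraction $C/i$ of the paths. So the average over $y$ of the right side is at most $C(\log n)^5\cE^K(F)$. The Cauchy--Schwarz inequality in the first term of \eqref{split} finishes the proof.
\end{proof}

\subsection{Conclusion}

With $\Lambda=\Lambda_R$, put $\Psi=\int_0^TP^\Lambda_s\Phi\,ds$ and $g_x=\Psi-E_x\Psi$. Then
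\[
\Phi=P_T^\Lambda\Phi+\sum_{x\in\Lambda}g_x,\qquad\sum_{x\in\Lambda}\|g_x\|_2^2=\mu\big(\Psi\,(\Phi-P_T^\Lambda\Phi)\big)\le CT .
\]
In particular $\sum_{x\in\Lambda}\|g_x\|_2\le CR\sqrt T$. Also $\|g_x\|_\infty\le CT$, and $g_x$ depends only on the spins in $\Lambda_{R+1}$. For large $n$, Lemma \ref{move} and \eqref{renew} give
\[
|\mu(\Phi F)|\le o(1)\,\|F\|_2+C(\log n)^3R\sqrt T\;\cE^K(F)^{1/2},
\]
where $o(1)$ does not depend on $F$.

Local functions form a core, so we may take $F=P^K_t\Phi$. For this function $\cE^K(F)\le\|\Phi\|_2^2/t$. Since $R^2T\le Cn^{39/8+7\varepsilon/8}$, we obtain
\[
\|P^K_{t_n}\Phi\|_2^2\le\mu(\Phi\,P^K_{t_n}\Phi)\to0\qquad\text{if }t_n\ge n^{39/8+\varepsilon}.
\]
So the fields are renewed at these times.

Finally, one exchange changes $Y^{(n)}(\varphi,\cdot)$ by at most $Cn^{-15/8-1}$, and only $O(n^2)$ bonds matter. Thus, under the Kawasaki dynamics,
\[
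\mathbb E\Big[\big(Y_t^{(n)}(\varphi)-Y_0^{(n)}(\varphi)\big)^2\Big]\le2t\,\cE^K\big(Y^{(n)}(\varphi,\cdot)\big)\le Ct\,n^{-15/4}.
\]
With the moment bounds of Section 3, the fields of all orders are frozen if $t_n=o(n^{15/4})$. This proves Theorem \ref{fields}(b). \qed

\section{Appendix}

We prove Lemma \ref{static}.

\subsection{Decay along a strip}

We first show that for finite $\Lambda\subset S$,
\begin{equation}\label{strip}
\langle\s_x\s_y\rangle_{\Lambda,0}\le Ce^{-c|h(x)-h(y)|/N}.
\end{equation}
The left side is the probability that $x$ and $y$ are connected in the free random cluster measure on $\Lambda$. By monotonicity it is at most the probability, in a large box, that they are joined by an open path lying in $S$. Such a path crosses at least $c|h(x)-h(y)|/N-C$ prescribed disjoint annuli $v+(\Lambda_{2N}\setminus\Lambda_N)$ with $v\in S$. The crossing estimate, applied to them one after the other, gives \eqref{strip}.

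Changing the spins in $W_L$ changes the field acting on $S\setminus W_L$ by a bounded amount at no more than $2N$ sites, all with $|h|=L+1$. Apply \eqref{field} and \eqref{strip} in $W_{r'}\setminus W_L$, and let $r'\to\infty$. This gives
\[
\nu^+(\s_x)-\nu^-(\s_x)\le CNe^{-c(|h(x)|-L)/N},\qquad x\in S\setminus W_L .
\]
Summing over $x$ proves (a).

The marginal of $\mu_S$ on $W_L$ is a mixture of Ising measures. Their fields differ from that of $\mu^+_{W_L}$ at no more than $2N$ sites, all with $|h|=L$. So the same argument proves (b).

\subsection{Concentration}

For either measure in (c), the mean of a spin at distance $d$ from the nearest plus line lies between $0$ and $C(1+d)^{-1/8}$, by \eqref{decay}. So the mean of $M$ lies between $0$ and $CLN^{7/8}\le CL^{15/8}$.

Since $W_{2L}$ has diameter at most $CL$, we have $\sum_{x,y\in W_{2L}}\mu(\s_x\s_y)\le CL^{15/4}$. By \eqref{gauss} and a passage to the limit, $M$ deviates from its mean by more than $s$ with probability at most $2\exp(-cs^2L^{-15/4})$. This proves (c) if $C_0$ is large.

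\subsection{Comparison of marginals}

Let $D=W_r\supset\Lambda_{2n}$, and let $A$ be the event that all spins on the outer boundary of $D$ equal $+1$. For $s\in\{-1,1\}^{\Lambda_n}$, the ratio of the marginals is
\[
\frac{\mu^+_D(s)}{\mu(s)}=\frac{\mu(A\mid s)}{\mu(A)} .
\]
This function of $s$ is increasing and has mean one under $\mu$. By the symmetry of $\mu$, its minimum divided by its maximum is
\[
\frac{\mu^+_D(\s\equiv-1\text{ on }\Lambda_n)}{\mu^+_D(\s\equiv+1\text{ on }\Lambda_n)} .
\]
In the random cluster expansion, this quotient is the probability that $\Lambda_n$ is not joined to the outer boundary of $D$, for the measure on $D\setminus\Lambda_n$ with both boundaries wired together. By the crossing estimate it is at least $c$. So the ratio of the marginals lies in $[c,1/c]$. Letting $r\to\infty$ proves (d). \qed

\end{document}
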